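\documentclass[11pt]{amsart}

\usepackage{amsfonts,amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{proposition}[equation]{Proposition}
\newcounter{thm}
\renewcommand{\thethm}{\Alph{thm}}
\newtheorem{maintheorem}[thm]{Theorem}
\newtheorem{maincorollary}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{remark}[equation]{Remark}

\newcommand{\R}{\mathbf R}
\newcommand{\C}{\mathbf C}
\newcommand{\HH}{\mathrm H}
\newcommand{\LH}[1]{L^p\mathrm H^{#1}_{\mathrm{dR}}}
\newcommand{\LHr}[1]{L^p\overline{\mathrm H^{#1}_{\mathrm{dR}}}}
\newcommand{\fk}{\mathfrak}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\renewcommand{\le}{\leqslant}
\renewcommand{\ge}{\geqslant}

\begin{document}

\title{Critical exponents of $L^p$-cohomology in arbitrary rank}
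\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We find the exact set of exponents $p$ for which $L^p$-cohomology is non-zero in degree equal to the rank, for every symmetric space of non-compact type and for every solvable group $\R^r\ltimes\R^n$ given by a diagonal action. Bourdon and R\'emy had treated $\mathrm{SL}_3(\R)$ and a one-parameter family of groups $\R^2\ltimes\R^3$, up to finitely many values of $p$. We also consider other degrees, for $p$ outside a finite set. For the non-positively curved solvable groups without Euclidean factor, we find all the degrees in which the reduced cohomology is non-zero. For symmetric spaces and $p>2$, we find the first such degree.

\medskip
\noindent 2020 Mathematics Subject Classification: 20F65, 20J06, 22E25, 22E41, 22E46, 53C35.

\noindent Keywords and phrases: $L^p$-cohomology, critical exponent, solvable Lie group, symmetric space, quasi-isometry, Langlands classification.
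\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents
\setlength{\parskip}{\smallskipamount}

\section*{Introduction}

\subsection*{Overview}
Let $p\in(1,+\infty)$ and $p'=p/(p-1)$. The de Rham $L^p$-cohomology $\LH{*}(M)$ of a Riemannian manifold is computed from the forms $\omega$ such that $\omega$ and $d\omega$ are $p$-integrable. The closure of $\{0\}$ in it is the \emph{torsion}, and the quotient by the torsion is the \emph{reduced} cohomology $\LHr{*}(M)$. Among Lie groups diffeomorphic to a Euclidean space, these topological vector spaces are quasi-isometry invariants \cite{Pa95,BR2}. For a negatively curved Lie group, $\LH{1}$ becomes non-zero when $p$ crosses an explicit value \cite{Pa07,CT}.

In rank $r$, one looks for such a threshold in degree $r$. Gromov \cite[p.~253]{G} asked whether the $L^p$-cohomology of a symmetric space vanishes below the rank. After partial results of L\'opez Neumann \cite{LN}, and of Stern for $p\le2$ \cite{St}, this was proved by Bader, Bader, Bader and Sauer \cite{BBBS}, who also showed that $\LH{r}$ is Hausdorff. Bourdon and R\'emy \cite{BR2} proved that $\LHr{r}$ is non-zero for large $p$, for symmetric spaces and for many solvable groups, and they recorded Cornulier's suggestion to study the threshold. In \cite{BR3} they computed it for $\mathrm{SL}_3(\R)$ and for a family $\mathcal S^{2,3}_{\rm straight}$ of groups $\R^2\ltimes\R^3$, leaving up to three values of $p$ undecided for each group. We know of no other irreducible higher rank space for which it has been computed.

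This paper extends both computations to arbitrary rank and dimension, with no value of $p$ left out.

\subsection*{The solvable groups $S_\alpha$}
Let $r,n\ge1$. As in \cite{BR3}, $\mathcal S^{r,n}$ is the family of groups $S_\alpha=\R^r\ltimes_\alpha\R^n$ with $\alpha=e^{\mathrm{diag}(\varpi_1,\dots,\varpi_n)}$, where the \emph{weights} $\varpi_i\in(\R^r)^*$ are non-zero. These groups have rank $r$. For $J\subset\{1,\dots,n\}$ put
$$\varpi_J=\sum_{j\in J}\varpi_j,\qquad Z_J=\sum_{j\in J}[0,1]\,\varpi_j,\qquad h=\varpi_1+\dots+\varpi_n .$$
The answer involves two quantities:
\begin{align*}
p_\alpha&=\sup\Bigl\{\max_i c_i\ :\ c\in[0,+\infty)^n,\ \sum_i c_i\varpi_i=h\Bigr\}\in[1,+\infty],\\
\kappa_\alpha(p)&=\min\bigl\{|J|\ :\ h/p\in Z_J\bigr\}.
\end{align*}
The exponent $p_\alpha$ is finite exactly when $0$ is not in the convex hull of the weights, that is, when $S_\alpha$ has a left-invariant metric of non-positive curvature \cite[Appendix]{BR3}.

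\begin{maintheorem}\label{thmA}
Let $S_\alpha\in\mathcal S^{r,n}$ and $p\in(1,+\infty)$.
\begin{enumerate}
\item Suppose $\kappa_\alpha(p)\ge r$. Then $\LH{k}(S_\alpha)=\{0\}$ for $k<r$, the space $\LH{r}(S_\alpha)$ is Hausdorff, and
$$\LH{r}(S_\alpha)\neq\{0\}\iff p>p_\alpha .$$
\item Suppose $\kappa_\alpha(p)<r$. Then $\LH{k}(S_\alpha)$ is zero for $k\le\kappa_\alpha(p)$, and is not Hausdorff for $\kappa_\alpha(p)<k\le r$.
\end{enumerate}
\end{maintheorem}

Case (1) applies to every $p$ unless $h$ is a non-negative combination of fewer than $r$ weights. It is thus the generic case when $n\ge r$.

The reduced cohomology can be described in all degrees. Let $\Gamma$ be the convex cone generated by the weights. For $I\ne\varnothing$ set $p_I=\sup\{t:h-t\varpi_I\in\Gamma\}$, so that $p_\alpha=\max_I p_I$. Consider the simplicial complex
$$\Delta_p=\{\varnothing\}\cup\{I\neq\varnothing:\ p<p_I\}.$$
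We use the convention that $\widetilde\HH^{-1}(\Delta_p;\R)\ne\{0\}$ exactly when $\Delta_p=\{\varnothing\}$.

\begin{maintheorem}\label{thmB}
Suppose that the weights of $S_\alpha\in\mathcal S^{r,n}$ span $(\R^r)^*$ and that $p_\alpha<+\infty$. If $p$ is none of the $p_I$, then for every $k$
$$\LHr{k}(S_\alpha)\ne\{0\}\iff\widetilde\HH^{k-r-1}(\Delta_p;\R)\neq\{0\}.$$
In particular, for such $p$, one has $\LHr{r}(S_\alpha)\ne\{0\}$ if and only if $p>p_\alpha$.
\end{maintheorem}

\begin{maincorollary}\label{corC}
Among the groups of Theorem \ref{thmB}, the exponent $p_\alpha$ is a quasi-isometry invariant. For all $n>r\ge1$, the irreducible non-positively curved groups in $\mathcal S^{r,n}$ fall into a continuum of quasi-isometry classes.
\end{maincorollary}

\subsection*{Symmetric spaces}
Let $X=G/K$ be a symmetric space of non-compact type and of rank $r$, where $G$ is the identity component of the isometry group. Let $\fk g$ be the Lie algebra of $G$. When $X$ is irreducible, define $p_X$ by Table \ref{tab1}. In general, let $p_X$ be the largest of the values attached to the irreducible factors.

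\begin{maintheorem}\label{thmD}
For every symmetric space $X$ of non-compact type and every $p\in(1,+\infty)$,
$$\LH{r}(X)\neq\{0\}\iff p>p_X .$$
\end{maintheorem}

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{ll|l||l|l}
$\fk g$&&$p_X$&$\fk g$&$p_X$\\ \hline
$\fk{sl}_n(\R)$&$n\ge2$&$n-1$&$\fk e_{6(6)},\ \fk e_{6(-26)}$&16\\
$\fk{sl}_n(\C)$&$n\ge2$&$2(n-1)$&$\fk e_{6(2)},\ \fk e_{6(-14)}$&32\\
$\fk{sl}_n(\mathbf H)$&$n\ge2$&$4\lfloor n^2/4\rfloor$&$\fk e_6(\C)$&44\\
$\fk{so}(r,n)$&$r<n$ or $r=n\ge4$&$r+n-2$&$\fk e_{7(7)},\ \fk e_{7(-25)}$&34\\
$\fk{su}(r,n)$&$r<n$ or $r=n\ge3$&$2(r+n-1)$&$\fk e_{7(-5)}$&52\\
$\fk{sp}(r,n)$&$r<n$&$r(4n+2)$&$\fk e_7(\C)$&98\\
$\fk{sp}(r,r)$&$r\ge2$&$(r-1)(4r+6)$&$\fk e_{8(8)},\ \fk e_{8(-24)}$&92\\
$\fk{sp}_{2r}(\R)$&$r\ge3$&$2r$&$\fk e_8(\C)$&272\\
$\fk{sp}_{2r}(\C)$&$r\ge3$&$r(r+1)$&$\fk f_{4(4)},\ \fk f_{4(-20)}$&22\\
$\fk{so}_{2r+1}(\C)$&$r\ge2$&$2r^2$&$\fk f_4(\C)$&44\\
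$\fk{so}_{2r}(\C)$&$r\ge4$&$r(r-1)$&$\fk g_{2(2)}$&6\\
$\fk{so}^*(4r)$&$r\ge3$&$(r-2)(4r+6)$&$\fk g_2(\C)$&20\\
$\fk{so}^*(4r+2)$&$r\ge2$&$r(4r+2)$&&
\end{tabular}
\medskip
\caption{The critical exponents of the irreducible symmetric spaces.}\label{tab1}
\end{table}

We deduce this from a statement which is not tied to degree $r$. Let $k_X(p)$ be the least $k$ such that $\HH^k(\fk g,K;U)\ne\{0\}$ for some irreducible $(\fk g,K)$-module $U$, \emph{not necessarily unitary}, whose $K$-finite matrix coefficients lie in $L^p(G)$. (If there is none, $k_X(p)=+\infty$.) The function $k_X$ is non-increasing. For $p>2$ it is finite, because some tempered module has non-zero cohomology \cite[III.5]{BW}, and Proposition \ref{prop-k} expresses it in terms of roots.

\begin{maintheorem}\label{thmE}
Let $p\in(1,+\infty)$, and let $m$ be the limit of $k_X(s)$ as $s$ decreases to $\max(p,p')$. Then $\LH{k}(X)=\{0\}$ for $k<m$. The space $\LH{m}(X)$ is Hausdorff, and it is non-zero if and only if $k_X(p)=m$.

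In particular, for all $p>2$ outside a finite set, $k_X(p)$ is the first degree in which the $L^p$-cohomology of $X$, reduced or not, is non-zero.
\end{maintheorem}

Since $m\ge r$, this contains the theorem of \cite{BBBS} quoted above, with a different proof.

\subsection*{About the proofs}
For Theorem \ref{thmA} we start from Pansu's method \cite{Pa08}, also used in \cite{BR2,BR3}: one enlarges the complex by adding differentials of $L^p$ forms, and one integrates along a contracting flow. We enlarge the complex separately in each variable of $\R^n$. It then has a filtration whose graded pieces can be contracted by \emph{different} flows. In degree $r$, what survives is a closed current whose components are indexed by vertices of a polyhedron, and closedness propagates from vertex to vertex along the edges. Theorem \ref{thmB} is obtained by localizing in frequency. The complexes $\Delta_p$ are real analogues of those which compute the Betti numbers of semigroup rings \cite{BH}.

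For Theorem \ref{thmE} we build a $G$-equivariant contracting homotopy, one degree at a time, in an algebra of convolution operators on $L^p(G)$. As in Gelfand's proof of Wiener's lemma, an obstruction produces a representation of the algebra. A related criterion for unitary cohomology, in terms of the group $C^*$-algebra, is given in \cite{BS}; for $p=2$ the use of representation theory goes back to Borel \cite{Bo}. We compute $k_X$ by the induction on Langlands parameters that Borel and Wallach use to prove vanishing below the rank \cite[V.3]{BW}. Theorem \ref{thmD} then becomes a finite optimization problem on the Satake diagram.

\begin{remark}
For $S_\alpha\in\mathcal S^{2,3}_{\rm straight}$ one can take $\varpi_i=(1,\mu_i)$ with $\sum\mu_i=0$ and $\mu_3\le\mu_2\le0<\mu_1$. Then $p_\alpha=3\mu_1/(\mu_1-\mu_2)$, which is the exponent of \cite{BR3}. Moreover $\kappa_\alpha(p)<2$ exactly when $\mu_2=0$ and $p\ge3$. So $\LH{2}(S_\alpha)$ is zero at $p=\frac32$ and non-zero at $p=3$; at $p=p_\alpha$ it is zero unless $p_\alpha=3$. These are the three values left open in \cite{BR3}.
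\end{remark}

\begin{remark}
The reduced and unreduced thresholds may differ. For the weights $(1,0,0)$, $(0,1,0)$, $(\frac14,\frac14,\pm1)$, Theorem \ref{thmA} shows that $\LH{3}\ne\{0\}$ exactly when $p\ge\frac32$, whereas $p_\alpha=3$.
\end{remark}

\begin{remark}
We do not determine the torsion of $S_\alpha$ above degree $r$, nor its reduced cohomology at every exponent $p_I$, nor the cohomology of $X$ above the degree $m$ of Theorem \ref{thmE}.
\end{remark}

\subsection*{Structure of the paper}
Section \ref{s1} recalls a regularization lemma. Sections \ref{s2} and \ref{s3} prove Theorems \ref{thmA} and \ref{thmB} and Corollary \ref{corC}. Section \ref{s4} proves Theorem \ref{thmE}, Section \ref{s5} computes $k_X$, and Section \ref{s6} proves Theorem \ref{thmD}.

\section{Currents and regularization}\label{s1}

Let $S$ be a connected Lie group with a left-invariant Riemannian metric. The space $\LH{*}(S)$ is the cohomology of the Banach complex $\Omega^p(S)$ of $L^p$ forms whose differential, taken as a current, is $L^p$. Write forms and currents in a left-invariant coframe. Let $\Omega^p_\infty(S)$ be the complex of forms whose coefficients have all their iterated left-invariant derivatives in $L^p$. Let $\Omega^p_{-\infty}(S)$ be the complex of currents whose coefficients are finite sums of iterated left-invariant derivatives of $L^p$ functions. The next lemma is standard.

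\begin{lemma}\label{reg}
The inclusions $\Omega^p_\infty(S)\subset\Omega^p(S)\subset\Omega^p_{-\infty}(S)$ induce isomorphisms in cohomology. The first one is a topological isomorphism.
\end{lemma}

\begin{proof}
Let $\phi$ be a smooth function of integral $1$ on the Lie algebra, supported near $0$. Let $\varphi_Y$ be right translation by $\exp Y$, and put
$$\mathsf R=\int\phi(Y)\,\varphi_Y^*\,dY,\qquad \mathsf B=-\int\phi(Y)\int_0^1\varphi_{tY}^*\,\iota_Y\,dt\,dY .$$
Cartan's formula gives $1-\mathsf R=d\mathsf B+\mathsf Bd$. Right translations are locally uniformly bounded on $L^p$ and act on left-invariant fields by the adjoint representation. So $\mathsf B$ preserves the $L^p$ forms and $\Omega^p_{\pm\infty}(S)$. The operator $\mathsf R$ acts on coefficients by right convolution with test functions, so it maps $\Omega^p_{-\infty}(S)$ into $\Omega^p_\infty(S)$. The homotopy formula then shows that $\mathsf B$ preserves $\Omega^p(S)$. On $\Omega^p_\infty(S)$ and $\Omega^p(S)$ all these maps are continuous.
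\end{proof}

Throughout, $\chi:\R\to[0,1]$ is a smooth function equal to $0$ on $(-\infty,1]$ and to $1$ on $[2,+\infty)$. From Section \ref{s3} on we use complex coefficients, which does not affect the statements.

\section{The groups $S_\alpha$: degrees up to the rank}\label{s2}

\subsection{Notation}
Fix $S_\alpha$ and $p$. Put $A=\R^r$, $\nu=h/p$ and $\kappa=\kappa_\alpha(p)$. After changing the sign of the first variable, $S_\alpha$ is $A\times\R^n$ with the left-invariant metric $|da|^2+\sum_ie^{2\varpi_i(a)}dx_i^2$. The fields $\partial/\partial a_l$ and $e^{-\varpi_i(a)}\partial_i$, where $\partial_i=\partial/\partial x_i$, are left-invariant. We write
$$d=d_A+\sum_id_i,\qquad d_i=dx_i\wedge\partial_i,\qquad d_I=\prod_{i\in I}d_i .$$
Let $L_J$ be the space of $L^p$ forms of the type $\sum_Mf_M\,da_M\wedge dx_J$. One has
\begin{equation}\label{norm}
\|f\,da_M\wedge dx_J\|_p=\|e^{(\nu-\varpi_J)(a)}f\|_{L^p(da\,dx)} .
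\end{equation}
For $b\in A$, let $\varphi_b(a,x)=(a+b,x)$. Then
\begin{equation}\label{flow}
\|\varphi_b^*\omega\|_p=e^{-(\nu-\varpi_J)(b)}\|\omega\|_p\qquad(\omega\in L_J).
\end{equation}

\subsection{Reduction to currents on $\R^n$}
Consider the spaces of currents
$$\Psi_J=\sum_{I\subset J}\bigl(d_IL_{J\setminus I}+d_Ad_IL_{J\setminus I}\bigr),\qquad\Psi=\bigoplus_J\Psi_J .$$
They are Banach spaces for the quotient norms. The maps $d_A:\Psi_J\to\Psi_J$ and $d_i:\Psi_J\to\Psi_{J\cup\{i\}}$ are bounded, so $\Psi$ is a Banach complex. Since $\Omega^p(S_\alpha)\subset\Psi\subset\Omega^p_{-\infty}(S_\alpha)$, Lemma \ref{reg} shows that
\begin{equation}\label{inj}
\LH{*}(S_\alpha)\to\HH^*(\Psi)\quad\text{is continuous and injective.}
\end{equation}

\begin{lemma}\label{acyclic}
If $\nu\notin Z_J$, the complex $(\Psi_J,d_A)$ is acyclic.
\end{lemma}

\begin{proof}
Separating $\nu$ from the compact convex set $Z_J$, we find $b\in A$ with $\nu(b)>\varpi_I(b)$ for all $I\subset J$. By \eqref{flow}, $\varphi_{tb}^*$ tends to $0$ exponentially on each of the corresponding $L_I$ as $t\to+\infty$. So $\Theta_t=-\int_0^t\varphi_{sb}^*\iota_b\,ds$ converges on them. The operator $\Theta_t$ anticommutes with the $d_i$, and $d_A\Theta_t+\Theta_td_A=1-\varphi_{tb}^*$. Hence, for $\beta,\gamma\in L_{J\setminus I}$,
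$$\Theta_t(d_I\beta+d_Ad_I\gamma)=\pm d_I\Theta_t\beta+d_I(1-\varphi_{tb}^*)\gamma\mp d_Ad_I\Theta_t\gamma$$
converges in $\Psi_J$. The limit operator $\Theta$ satisfies $d_A\Theta+\Theta d_A=1$ on $\Psi_J$.
\end{proof}

\begin{proposition}\label{boundary}
One has $\LH{k}(S_\alpha)=\{0\}$ for $k<\kappa$. The space $\LH{\kappa}(S_\alpha)$ is Hausdorff. It embeds in the space of closed currents $T=\sum T_J\,dx_J$ on $\R^n$, where $T_J$ lies in the Sobolev space $W^{-n,p}(\R^n)$ and $J$ ranges over the sets such that $|J|=\kappa$ and $\nu$ is interior to $Z_J$ in $A^*$.
\end{proposition}

\begin{proof}
The sum $\Psi'$ of the $\Psi_J$ with $\nu\in Z_J$ is a closed subcomplex of $\Psi$, which is zero in degrees $<\kappa$. Filter $\Psi/\Psi'$ by $|J|$. The graded pieces are acyclic by Lemma \ref{acyclic}, so $\HH^*(\Psi')\to\HH^*(\Psi)$ is bijective. With \eqref{inj}, this gives the vanishing.

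It also shows that the space of $\kappa$-cocycles of $\Psi$ is the algebraic direct sum of $d\Psi^{\kappa-1}$ and of the closed subspace of $\kappa$-cocycles of $\Psi'$. By the open mapping theorem, $d\Psi^{\kappa-1}$ is closed. So $\LH{\kappa}(S_\alpha)$ is Hausdorff by \eqref{inj}, and it embeds in the space of $\kappa$-cocycles of $\Psi'$.

Such a cocycle is a sum $T=\sum_{|J|=\kappa}T_J\,dx_J$, with $T_J\,dx_J=\sum_{I\subset J}d_I\beta_I$ and $\beta_I\in L_{J\setminus I}$. Since $d_AT=0$, it does not depend on $a$. Integrating against a test function of $a$ gives $T_J\in W^{-n,p}(\R^n)$.

Suppose that $\nu$ is not interior to $Z_J$. There is then $b\ne0$ with $\nu(b)\ge\varpi_I(b)$ for all $I\subset J$. By \eqref{flow}, the operators $\varphi_{tb}^*$, $t\ge0$, have norm at most $1$ on each $L_{J\setminus I}$. They move compact supports to infinity, so $\varphi_{tb}^*\beta_I\to0$ as currents. As $T_J\,dx_J$ is invariant, it is zero.
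\end{proof}

\subsection{Vanishing in degree $r$}
Consider the polyhedron
$$\mathcal P=\Bigl\{c\in[0,+\infty)^n:\ \sum c_i\varpi_i=\nu\Bigr\}.$$

\begin{proposition}\label{pivot}
If $\kappa\ge r$ and $\LH{r}(S_\alpha)\ne\{0\}$, then $p>p_\alpha$.
\end{proposition}

\begin{proof}
By Proposition \ref{boundary}, $\kappa=r$ and there is a non-zero current $T$ as described there. If $T_J\ne0$, then $(\varpi_j)_{j\in J}$ is a basis of $A^*$ in which the coordinates of $\nu$ belong to $(0,1)$. They define a vertex $c_J$ of $\mathcal P$ whose support is exactly $J$. Call these vertices \emph{marked}.

The edges of $\mathcal P$ at a marked vertex $c_J$ are the sets $\mathcal P\cap\R^{J\cup\{i\}}$, $i\notin J$. Fix such an $i$. We have $\partial_iT_J\neq0$, since otherwise the mollifications of $T_J$ would be $L^p$ functions independent of $x_i$. But the coefficient of $dx_{J\cup\{i\}}$ in $dT$ is zero. So $T_{J'}\ne0$ for some other subset $J'$ of $J\cup\{i\}$, and the edge is the segment $[c_J,c_{J'}]$.

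The graph of $\mathcal P$ is connected. Hence all vertices are marked and all edges are bounded. Thus $\mathcal P$ is the convex hull of its marked vertices, a compact subset of $[0,1)^n$. This means that $p_\alpha<p$.
\end{proof}

\subsection{Torsion}

\begin{proposition}\label{torsion}
If $\kappa<k\le r$, then $\LH{k}(S_\alpha)$ is not Hausdorff.
\end{proposition}

\begin{proof}
Suppose that it is. Then every exact $k$-form has a primitive of controlled norm. By Stokes' formula there is $C$ such that
\begin{equation}\label{closed}
\Bigl|\int d\beta\wedge\gamma\Bigr|\le C\,\|d\beta\|_p\,\|d\gamma\|_{p'}
\end{equation}
for all test forms $\beta$ and $\gamma$ of degrees $k-1$ and $r+n-k$. We shall derive the same inequality on a Euclidean space, where it fails.

Choose $J_0$ with $|J_0|=\kappa$ and $\nu\in Z_{J_0}$, and a vertex $c$ of $\{c\in[0,1]^{J_0}:\sum c_i\varpi_i=\nu\}$. No $c_i$ is zero, by minimality of $\kappa$. Let $I=\{i:c_i=1\}$ and $J=J_0\setminus I$, and let $I'$ be the complement of $J_0$. Since $c$ is a vertex, the functions $t_j=\varpi_j(a)$, $j\in J$, are linearly independent. Complete them to linear coordinates $(t,y)$ on $A$, with $y\in\R^m$ and $m=r-|J|$. Put $z=(x_i)_{i\notin J}$. Then
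\begin{equation}\label{weights}
\Bigl(\frac hp-\varpi_I\Bigr)(a)=\sum_{j\in J}c_jt_j,\qquad\Bigl(\frac h{p'}-\varpi_{I'}\Bigr)(a)=\sum_{j\in J}(1-c_j)t_j .
\end{equation}
Fix non-zero test functions $g$ on $\R$ and $\phi$ of the variable $z$. The closed forms
$$\omega=\bigwedge_{j\in J}d\bigl(\chi(t_j)g'(x_j)\bigr),\qquad\eta=\bigwedge_{j\in J}d\bigl(\chi(t_j)g(x_j)\bigr)$$
on $\R^J\times\R^J$ satisfy $\int\omega\wedge\eta=\pm\|g'\|_2^{2|J|}\ne0$.

Let $l=k-\kappa$, so that $1\le l\le m$. Let $u$ and $v$ be test forms on $\R^m$ of degrees $l-1$ and $m-l$. With $\zeta_N=\prod_{j\in J}(1-\chi(t_j-N))$, apply \eqref{closed} to
$$\beta=\zeta_N\,\phi(\varepsilon z)\,u\wedge\omega\wedge dx_I,\qquad\gamma=\zeta_N\,\phi(\varepsilon z)\,v\wedge\eta\wedge dx_{I'} .$$
Multiply by $\varepsilon^{n-|J|}$ and let $\varepsilon\to0$. The terms in which $\phi$ is differentiated disappear, since they carry a factor $\varepsilon$ and $a$ stays in a compact set.

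Next let $N\to+\infty$. In the $j$-th factor of $\omega$ or $\eta$, the $dt_j$ term has compact support. The $dx_j$ term is supported in $t_j\ge1$; by \eqref{norm} and \eqref{weights}, it is weighted by $e^{-(1-c_j)t_j}$ for $\omega$ and by $e^{-c_jt_j}$ for $\eta$. As $0<c_j<1$, dominated convergence applies and the terms containing $d\zeta_N$ disappear. The weights do not depend on $y$, so we are left with
$$\Bigl|\int_{\R^m}du\wedge v\Bigr|\le C'\,\|du\|_p\,\|dv\|_{p'},$$
where $C'$ is independent of $u$ and $v$. Pulling back by $y\mapsto sy$ preserves the left side and multiplies the right side by $s$. Letting $s\to0$ gives $\int du\wedge v=0$ for all $u$ and $v$, which is absurd.
\end{proof}

\section{The groups $S_\alpha$: reduced cohomology}\label{s3}

\subsection{Localization in frequency}
We keep the notation of Section \ref{s2}, and assume the hypotheses of Theorem \ref{thmB}. The cone
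$$C=\{a\in A:\ \varpi_i(a)\ge0\text{ for all }i\}$$
has non-empty interior, and its dual cone is $\Gamma$. The form $h$ is interior to $\Gamma$. Since $p$ is none of the $p_I$, the form $\nu-\varpi_I$ is interior to $\Gamma$ if $I\in\Delta_p$, and lies outside $\Gamma$ otherwise.

For a compact set $Q\subset(\R\setminus\{0\})^n$, let $E_Q\subset L^p(\R^n)$ be the closed subspace of functions whose Fourier transform is supported in $Q$. Each $\partial_i$ is bounded and invertible on $E_Q$. Let $\Omega_Q\subset\Omega^p(S_\alpha)$ be the subcomplex of forms whose coefficients belong to $E_Q$ for almost every $a$.

\begin{proposition}\label{freq}
The space $\HH^k(\Omega_Q)$ is Hausdorff and isomorphic to $E_Q\otimes\widetilde\HH^{k-r-1}(\Delta_p)$, compatibly with inclusions $Q\subset Q'$.
\end{proposition}

\begin{proof}
\emph{Step 1: restriction to $C$.} Let $\chi_i=\chi\circ\varpi_i$, and let $\iota_i$ be the inner product with $\partial/\partial x_i$. The operator $B_i=(1-\chi_i)\partial_i^{-1}\iota_i$ is bounded for the $L^p$ norm, because $\partial/\partial x_i$ has length at most $e^2$ on the support of $1-\chi_i$. So is
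$$R_i:=1-dB_i-B_id=\chi_i+d\chi_i\wedge\partial_i^{-1}\iota_i .$$
Hence $B_i$ and $R_i$ act on $\Omega_Q$. They do not enlarge supports in the variable $a$, and $R_1\cdots R_n$ maps $\Omega_Q$ into the subcomplex $\Omega_Q^C$ of forms supported in $C\times\R^n$. So the inclusion $\Omega_Q^C\subset\Omega_Q$ is a homotopy equivalence.

Over $C$ the $dx_i$ have length at most $1$, so the $d_i$ are bounded for the $L^p$ norm. Thus $\Omega^C_Q=\bigoplus_IF_I\wedge dx_I$. Here $F_I$ is the complex of $E_Q$-valued forms $\omega$ on $A$, supported in $C$, such that $e^\mu\omega$ and $e^\mu d_A\omega$ are $L^p$, where $\mu=\nu-\varpi_I$.

\emph{Step 2: if $I\notin\Delta_p$, then $F_I$ is acyclic.} There is $b\in C$ with $\mu(b)<0$. For $t\ge0$ the operator $\varphi_{-tb}^*$ preserves the support condition and has norm $e^{t\mu(b)}$. So $\int_0^\infty\varphi_{-tb}^*\iota_b\,dt$ is a contracting homotopy.

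\emph{Step 3: if $I\in\Delta_p$, then integration over $A$ identifies $\HH^*(F_I)$ with $E_Q$, placed in degree $r$.} There is $c>0$ with $\mu(a)\ge c|a|$ on $C$. For a $j$-form $\omega\in F_I$ and $a\ne0$, put
$$\Theta\omega(a)=-\int_1^\infty s^{j-1}\iota_a\bigl(\omega(sa)\bigr)\,ds .$$
This form is supported in $C$, and $d_A\Theta+\Theta d_A=1$ on $A\setminus\{0\}$. Let $f=e^\mu|\omega|$. For $|a|\ge1$, the substitution $t=(s-1)|a|$ gives
$$e^{\mu(a)}|\Theta\omega(a)|\le\int_0^\infty(1+t)^re^{-ct}f\bigl(a+t\,a/|a|\bigr)\,dt .$$
The maps $a\mapsto a+t\,a/|a|$ are injective with Jacobian at least $1$. So the right side has $L^p$ norm $O(\|f\|_p)$. Consequently $B=\chi(|a|)\Theta$ acts on $F_I$, and $1-d_AB-Bd_A$ maps $F_I$ into the subcomplex of forms supported in the convex body $C\cap\{|a|\le2\}$. Since $B$ preserves this subcomplex, it has the same cohomology as $F_I$.

It remains to apply the Poincar\'e lemma with supports in a convex body \cite[Section 3]{CM}. The Bogovski\u{\i} operator is bounded on $L^p$, preserves the support condition, and is a homotopy between the identity and $\omega\mapsto\theta\int_A\omega$, where $\theta$ is a fixed test $r$-form of integral $1$. By Fubini's theorem the same holds for $E_Q$-valued forms.

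\emph{Step 4.} Discard the components with $I\notin\Delta_p$ and integrate the others over $A$. This defines a continuous chain map of degree $-r$ from $\Omega_Q^C$ to the complex $\bigoplus_{I\in\Delta_p}E_Q\,dx_I$, whose differential is induced by $\sum d_i$. Filtering by $|I|$, we see from Steps 2 and 3 that it is an isomorphism in cohomology. Let $e_I$ be the elementary cochain of the face $I$, which has degree $|I|-1$. The map $f\otimes e_I\mapsto d_If$ identifies the target with the tensor product of $E_Q$ and the augmented cochain complex of $\Delta_p$. The cohomology of the latter is Hausdorff, and the proposition follows.
\end{proof}

\subsection{Proofs of the results on $S_\alpha$}

\begin{proof}[Proof of Theorem \ref{thmB}]
A test function $\psi$ on $(\R\setminus\{0\})^n$ defines a Fourier multiplier $M_\psi$ in the variable $x$. It is a bounded chain map from $\Omega^p(S_\alpha)$ to $\Omega_Q$, for any $Q\supset\operatorname{supp}\psi$. Let $\theta$ be a test function on $\R$ equal to $1$ near $0$, and let $\psi_j(\xi)=\prod_i(\theta(\xi_i/j)-\theta(j\xi_i))$. Since $1<p<+\infty$, the $M_{\psi_j}$ converge strongly to the identity.

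Suppose $\widetilde\HH^{k-r-1}(\Delta_p)=\{0\}$. A closed $k$-form $\omega$ is the limit of the forms $M_{\psi_j}\omega$, which are exact by Proposition \ref{freq}. So the reduced cohomology vanishes.

Otherwise, take $Q$ with non-empty interior and a cocycle $\omega$ whose class in $\HH^k(\Omega_Q)$ is non-zero. Let $\psi$ be equal to $1$ near $Q$, with support $Q'$. If $\omega=\lim d\beta_j$ in $\Omega^p(S_\alpha)$, then $\omega=\lim dM_\psi\beta_j$ in $\Omega_{Q'}$. This is impossible, because $\HH^k(\Omega_{Q'})$ is Hausdorff and $\HH^k(\Omega_Q)$ injects into it.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmA}]
If $|J|<r$, then $Z_J$ has empty interior. So (2) follows from Propositions \ref{boundary} and \ref{torsion}. In (1), Propositions \ref{boundary} and \ref{pivot} give everything except the non-vanishing for $p>p_\alpha$. For such $p$, a vertex of $\mathcal P$ has coordinates $<1$ and is supported on linearly independent weights. As $\kappa\ge r$, the weights span $A^*$. Theorem \ref{thmB} then applies, with $\Delta_p=\{\varnothing\}$.
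\end{proof}

\begin{proof}[Proof of Corollary \ref{corC}]
By Theorem \ref{thmB}, $r$ is the only degree with non-zero reduced cohomology for large $p$, and $p_\alpha$ is determined by the reduced cohomology in that degree. So both are invariant under quasi-isometry. Now let $\varpi_1,\dots,\varpi_r$ be a basis, and let the other weights be equal to $t(\varpi_1+\dots+\varpi_r)$, with $t\ge1$. The group is irreducible and non-positively curved by \cite[Appendix]{BR3}, and $p_\alpha=\max\{1+(n-r)t,\ n-r+1/t\}=1+(n-r)t$.
\end{proof}

\section{Symmetric spaces: equivariant homotopies}\label{s4}

Let $\fk g=\fk k\oplus\fk p$ be the Cartan decomposition, and $Z(\fk g)$ the center of the enveloping algebra. A \emph{module} will be a $(\fk g,K)$-module $U$ of finite length, and we write $\HH^*(U)=\HH^*(\fk g,K;U)$. We say that $U$ is \emph{of class $L^p$} if its $K$-finite matrix coefficients lie in $L^p(G)$. This property passes to subquotients. It also passes to larger exponents: the derivatives of a coefficient are coefficients, so these are bounded by the Sobolev inequality.

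For a Banach representation $W$ of $G$, with smooth vectors $W^\infty$, let $\HH^*(W)$ be the cohomology of the complex $C^k(W)=(W^\infty\otimes\Lambda^k\fk p^*)^K$. Let $R$ be the right regular representation on $V=L^p(G)$. Then $C^*(V)$ consists of the forms on $X$ all of whose covariant derivatives are $L^p$. This is the complex $\Omega^p_\infty$ of the Iwasawa group $AN\simeq X$. So Lemma \ref{reg} gives a topological isomorphism
$$\LH{*}(X)\simeq\HH^*(V).$$

\subsection{An algebra of convolution operators}
Let $\cA$ be the closure of $R(C_c^\infty(G))$ for the operator norm on $V$. The group $G\times G$ acts on $\cA$ by left and right multiplication, continuously and isometrically. Let $\cA^\infty$ be the space of smooth vectors; note that $\cA^\infty\cA\cA^\infty\subset\cA^\infty$. Let $\cE$ be the algebra of operators on $V^\infty$ of the form $R(u)+s$, where $u$ is a compactly supported distribution on $G$ and $s\in\cA^\infty$. Then $\cA^\infty$ is a two-sided ideal of $\cE$, and $Z(\fk g)$ is central in $\cE$.

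An \emph{$\cA$-representation} is a continuous isometric Banach representation $(\pi,W)$ of $G$ such that $\|\pi(f)\|\le\|R(f)\|$ for all $f\in C_c^\infty(G)$. Closed invariant subspaces of $V$ are examples. Such a $\pi$ extends to $\cA$, and $t=R(u)+s\in\cE$ acts on $W^\infty$ by $\pi(u)+\pi(s)$. This depends only on $t$, because its composition with any $\pi(f)$ is $\pi(R(f)t)$.

\begin{lemma}\label{KS}
Let $W$ be an $\cA$-representation and $U\subset W^\infty$ a module. Then $U$ is of class $L^s$ for every $s>\max(p,p')$. If $W=V$, then $U$ is of class $L^p$.
\end{lemma}

\begin{proof}
Since $U$ is admissible, its $K$-finite linear forms are restrictions of elements $\ell\in W^*$. So its coefficients are functions $c(g)=\ell(\pi(g)u)$, and $|\int cf|\le\|\ell\|\,\|u\|\,\|R(f)\|$. By the Kunze--Stein phenomenon \cite{Co} and interpolation, $\|R(f)\|\le C_s\|f\|_{s'}$ whenever $1\le s'<\min(p,p')$. Hence $c\in L^s(G)$. If $W=V$, one can take for $\ell$ the integration against a test function, and $c\in L^p(G)$ by Young's inequality.
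\end{proof}

Let $e_k\in\cE\otimes\mathrm{End}(\Lambda^k\fk p^*)$ be the idempotent given by averaging over $K$. Let $\cE^{k,l}$ be the space of matrices $t\in\cE\otimes\mathrm{Hom}(\Lambda^k\fk p^*,\Lambda^l\fk p^*)$ with $e_lte_k=t$. We write $1$ for the unit $e_k$ of $\cE^{k,k}$. An element of $\cE^{k,l}$ maps $C^k(W)$ continuously to $C^l(W)$, for every $\cA$-representation $W$. The differential $d$ and the codifferential $d^*$ are such matrices.

By Kuga's lemma \cite[II.2]{BW}, the Laplacian $\square=dd^*+d^*d$ is the Casimir element up to sign, so it commutes with all these matrices. It is elliptic. Averaging over $K$ a local fundamental solution at the base point, and cutting it off, we get in each degree $t_0,\sigma\in\cE^{k,k}$ with
\begin{equation}\label{param}
t_0\square=1-\sigma,\qquad\text{the entries of $\sigma$ being in }R(C_c^\infty(G)).
\end{equation}

\subsection{Partial homotopies}

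\begin{definition}
A \emph{homotopy of length $j$} is a sequence $b_k\in\cE^{k,k-1}$, $0\le k\le j$, with $b_0=0$, such that $db_k+b_{k+1}d=1$ in $\cE^{k,k}$ for all $k<j$.
\end{definition}

Suppose that one is given, and put $\Pi=1-db_j\in\cE^{j,j}$. Since $db_jd=d$ in degree $j-1$, we have
$$\Pi d=0,\qquad d\Pi=d,\qquad\Pi^2=\Pi .$$
For an $\cA$-representation $W$, let $\mathcal H(W)=\{v\in C^j(W):dv=0,\ \Pi v=v\}$.

\begin{lemma}\label{harm}
One has $\HH^k(W)=\{0\}$ for $k<j$. The space $\HH^j(W)$ is Hausdorff and isomorphic to $\mathcal H(W)$. If it is non-zero, then $W^\infty$ contains a module $U$ with $\HH^j(U)\ne\{0\}$.
\end{lemma}

\begin{proof}
The vanishing is clear. A $j$-cocycle $v$ is cohomologous to $\Pi v$, and is exact if and only if $\Pi v=0$. This gives the second assertion.

Let $v\in\mathcal H(W)$ be non-zero, and let $z\in Z(\fk g)$ have no constant term. Then $zv\in\mathcal H(W)$, since $z$ is central. By Wigner's lemma \cite[I.4]{BW}, $z$ acts by zero in cohomology. Hence $zv=0$. So the components of $v$ are $K$-finite and $Z(\fk g)$-finite, and by Harish-Chandra's theorem they generate a $(\fk g,K)$-module $U$ of finite length. The cocycle $v$ has values in $U$, and it is not exact even in $C^*(W)$.
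\end{proof}

The main point is the following converse.

\begin{lemma}\label{wiener}
If $\mathcal H(W)=\{0\}$ for every $\cA$-representation $W$, the homotopy extends to one of length $j+1$.
\end{lemma}

\begin{proof}
Let $\mathcal L$ be the set of matrices $t\,d+t'(1-\Pi)$, where $d\in\cE^{j,j+1}$ and $t,t'$ are matrices over $\cE$ with any common number of rows. It is stable under left multiplication. We have $\square\Pi=\Pi\square=\Pi d^*d$, so $\square=\Pi d^*d+\square(1-\Pi)$ belongs to $\mathcal L$. By \eqref{param},
$$1-\sigma\in\mathcal L .$$

Let $M$ be the Banach space of rows of length $\dim\Lambda^j\fk p^*$ with entries in $\cA$. Let $M_0$ be the closure in $M$ of the set of rows $s\,d+s'(1-\Pi)$, where $s$ and $s'$ have entries in $\cA^\infty$. Left multiplication by $R(g)$ makes $W=M/M_0$ an $\cA$-representation. If a row $t\in\mathcal L$ has its entries in $\cA^\infty$, then $t\in M_0$. Indeed $R(f)t\in M_0$ for every test function $f$, and $R(f)t\to t$ when $f$ runs through an approximate identity.

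The rows of $\sigma$ define a cochain $v\in C^j(W)$. The matrices
$$d\sigma=d-d(1-\sigma),\qquad(1-\Pi)\sigma=(1-\Pi)-(1-\Pi)(1-\sigma)$$
belong to $\mathcal L$ and have entries in $\cA^\infty$. So $dv=0$ and $\Pi v=v$. By hypothesis $v=0$, which means that the rows of $\sigma$ lie in $M_0$.

We can therefore write $\sigma=s\,d+s'(1-\Pi)+\epsilon$, where all three coefficients $s,s',\epsilon$ have entries in $\cA^\infty$ and $\epsilon$ has arbitrarily small norm. Multiplying on the left by $e_j$, we may assume that $\epsilon\in\cE^{j,j}$. Then $1-\epsilon$ belongs to $\mathcal L$, and it has the inverse $1+\epsilon+\epsilon\bigl(\sum_{i\ge0}\epsilon^i\bigr)\epsilon$ in $\cE^{j,j}$. Thus $1=t\,d+t'(1-\Pi)$ for some $t,t'$. Multiplying on the right by $\Pi$ gives $\Pi=t\,d$. We set $b_{j+1}=e_jte_{j+1}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thmE}]
There is a homotopy of length $0$. Suppose that we have one of length $j<m$. If $\mathcal H(W)\neq\{0\}$ for some $\cA$-representation $W$, Lemmas \ref{harm} and \ref{KS} provide a module with non-zero $\HH^j$ which is of class $L^s$ for all $s>\max(p,p')$. One of its irreducible subquotients has the same properties, and this contradicts $j<m$. So the homotopy extends, by Lemma \ref{wiener}.

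We thus reach a homotopy of length $m$. Lemma \ref{harm}, applied to $V$, gives the vanishing and the Hausdorff property. With Lemma \ref{KS}, it also shows that $\HH^m(V)\ne\{0\}$ implies $k_X(p)\le m$. The inequality $k_X(p)\ge m$ always holds, by monotonicity.

Conversely, let $U$ be irreducible, of class $L^p$, with $\HH^m(U)\neq\{0\}$. A non-zero $K$-finite linear form on $U$ embeds it in $V^\infty$ through matrix coefficients. The vectors of $U$ are weakly analytic, so its closure $W$ in $V$ is $G$-invariant. By admissibility, $U$ is the space of $K$-finite vectors of $W$. Hence $\mathcal H(W)\simeq\HH^m(U)$ is non-zero, and it is contained in $\mathcal H(V)\simeq\HH^m(V)$.
\end{proof}

\section{Cohomological modules of class $L^p$}\label{s5}

\subsection{Notation and classical facts}
Let $\fk a\subset\fk p$ be a maximal abelian subspace. Choose a Cartan subalgebra containing $\fk a$, and compatible positive systems for the roots of $\fk g_\C$ and for the restricted roots. Let $\rho$ be the half-sum of the positive roots of $\fk g_\C$, and $\rho_0=\rho|_{\fk a}$. Let $\beta_1,\dots,\beta_r$ be the simple restricted roots. For $\lambda,\lambda'\in\fk a^*$, write $\lambda\le\lambda'$ (resp.\ $\lambda\ll\lambda'$) if the coordinates of $\lambda'-\lambda$ in this basis are non-negative (resp.\ positive).

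Let $P=M_PA_PN_P$ be a standard parabolic subgroup. Let $\Sigma_P\subset\{1,\dots,r\}$ index the simple restricted roots of $M_P$, and let $X_P$ be the symmetric space of $M_P$. We view $\fk a_P^*$ as the orthogonal of $\{\beta_i:i\in\Sigma_P\}$ in $\fk a^*$. Let $\mathsf W^P$ be the set of elements $w$ of the Weyl group of $\fk g_\C$ such that $w^{-1}$ keeps positive the positive roots of $(\fk m_P)_\C$. The length of $w$ is $\ell(w)$. One says that $P$ is \emph{cuspidal} if $M_P$ has discrete series. Normalized induction is denoted by $I(P,\tau,\nu)$. We use four known results.

\begin{itemize}
\item[(F1)] \emph{Langlands classification}, in the form for submodules \cite[IV.4.11, IV.4.13]{BW}. Let $\tau$ be irreducible and tempered, and suppose $\langle\operatorname{Re}\nu,\beta_i\rangle>0$ for $i\notin\Sigma_P$. Then $I(P,\tau,-\nu)$ has a unique irreducible submodule $U$. Every irreducible module arises in this way, and it determines $\lambda_U:=\operatorname{Re}\nu$. The constituents $U'$ of $I(P,\tau,-\nu)/U$ satisfy $\lambda_{U'}\le\lambda_U$ and $\lambda_{U'}\ne\lambda_U$.

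\item[(F2)] An irreducible tempered representation is a direct summand of a representation unitarily induced from a discrete series \cite[IV.3]{BW}.

\item[(F3)] For $p>2$, an irreducible module $U$ is of class $L^p$ if and only if $\lambda_U\ll(1-\frac2p)\rho_0$ \cite[Theorem 8.48, Proposition 8.61]{Kn}. (It suffices to test the coordinates outside $\Sigma_P$, since $(1-\frac2p)\rho_0-\lambda_U$ has positive scalar product with $\beta_i$ for $i\in\Sigma_P$.)

\item[(F4)] \emph{Cohomology of induced modules} \cite[III.3.3, II.5]{BW}. If $\tau$ is a discrete series of $M_P$ and $\HH^k(I(P,\tau,-\nu))\ne\{0\}$, there is $w\in\mathsf W^P$ with $\nu=w\rho|_{\fk a_P}$ and $k\ge\ell(w)+\frac12\dim X_P$. Conversely, if $P$ is cuspidal and $w\in\mathsf W^P$, there is a discrete series $\tau$ such that $I(P,\tau,-w\rho|_{\fk a_P})$ has non-zero cohomology in degree $\ell(w)+\frac12\dim X_P$.
\end{itemize}

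\subsection{A formula for $k_X$}

\begin{definition}
A \emph{datum} is a pair $(P,w)$, with $P$ standard and cuspidal and $w\in\mathsf W^P$, such that $\lambda_{P,w}:=w\rho|_{\fk a_P}$ is dominant in $\fk a^*$. Its \emph{degree} is $\ell(w)+\frac12\dim X_P$.
\end{definition}

\begin{proposition}\label{prop-k}
For $p>2$, the integer $k_X(p)$ is the least degree of a datum such that $\lambda_{P,w}\ll(1-\frac2p)\rho_0$.
\end{proposition}

\begin{proof}
Call this least degree $k_0$, and let $(P,w)$ realize it. Put $\lambda=\lambda_{P,w}$. By (F4), some $I(P,\tau,-\lambda)$ has cohomology in degree $k_0$, and so does one of its constituents $U$. By induction in stages, $I(P,\tau,-\lambda)$ is a direct sum of modules as in (F1) with parameter $\lambda$. So $\lambda_U\le\lambda$, and $U$ is of class $L^p$ by (F3). Hence $k_X(p)\le k_0$.

Conversely, let $U$ be irreducible of class $L^p$. We show that $\HH^k(U)=\{0\}$ for all $k<k_0$. By Wigner's lemma we may assume that $U$ has the infinitesimal character of the trivial module. There are finitely many such $U$, so we can argue by induction on $\lambda_U$. Embed $U$ in $I=I(P,\tau,-\nu)$ as in (F1), and consider the exact sequence
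$$\HH^{k-1}(I/U)\to\HH^k(U)\to\HH^k(I).$$
The first term is zero by (F1), (F3) and the induction hypothesis. By (F2), $I$ is a direct summand of some $I(P',\tau',-\nu')$, with $\tau'$ a discrete series and $\operatorname{Re}\nu'=\lambda_U$. If the last term were non-zero, (F4) would give a datum $(P',w)$ of degree at most $k$ with $\lambda_{P',w}=\lambda_U$. By (F3), this contradicts $k<k_0$.
\end{proof}

\section{The critical exponent of a symmetric space}\label{s6}

\subsection{Data of degree $r$}
Write
$$2\rho_0=\sum_ih_i\beta_i,\qquad\mu_i=\langle\rho_0,\beta_i^\vee\rangle=\dim\fk g_{\beta_i}+2\dim\fk g_{2\beta_i},\qquad a_{ij}=-\langle\beta_j,\beta_i^\vee\rangle\quad(j\ne i).$$
A \emph{lift} of the node $i$ is a simple root of $\fk g_\C$ which restricts to $\beta_i$. The lifts are the white nodes of the Satake diagram.

\begin{definition}
A \emph{pattern} consists of
\begin{itemize}
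\item a set $\Sigma\subset\{1,\dots,r\}$ of pairwise non-adjacent nodes with $\mu_i=1$,
\item a lift $\tilde\beta_i$ of each $i\notin\Sigma$,
\item an arrow, $j\to i$ or $i\to j$, for each pair of chosen lifts which are adjacent in the Dynkin diagram of $\fk g_\C$.
\end{itemize}
Put $\tilde a_{ij}=-\langle\tilde\beta_j,\tilde\beta_i^\vee\rangle$, and define numbers $\delta_i$ by
\begin{equation}\label{delta}
\delta_i=1+\sum_{j\to i}\tilde a_{ij}\delta_j\quad(i\notin\Sigma),\qquad2\delta_i=1+\sum_{j\ne i}a_{ij}\delta_j\quad(i\in\Sigma).
\end{equation}
The \emph{margin} at $i$ is $\mu_i-2\delta_i+\sum_{j\neq i}a_{ij}\delta_j$. The pattern is \emph{dominant} if all margins are non-negative.
\end{definition}

\begin{lemma}\label{patterns}
A datum with $\lambda_{P,w}\ll\rho_0$ has degree at least $r$. The forms $\lambda_{P,w}$ attached to those of degree $r$ are exactly the forms $\rho_0-\sum\delta_i\beta_i$ attached to the dominant patterns.
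\end{lemma}

\begin{proof}
Let $\Sigma=\Sigma_P$. For $i\notin\Sigma$, the $i$-th coordinate of $\rho_0-\lambda_{P,w}$ is the sum of the coefficients of the lifts of $i$ in $\rho-w\rho$. It is positive, so a reduced word for $w$ contains the reflection in a lift of $i$. Hence $\ell(w)\ge r-|\Sigma|$. Next, $\dim X_P$ is $|\Sigma|$ plus the number of positive restricted roots of $M_P$, counted with multiplicity. So $\frac12\dim X_P\ge|\Sigma|$, and the degree is at least $r$.

Equality holds if and only if two conditions are met. First, the nodes of $\Sigma$ are pairwise non-adjacent and have $\mu_i=1$. Second, $w$ is the product, in some order, of the reflections in one lift $\tilde\beta_i$ of each $i\notin\Sigma$. Conversely, these conditions imply that $w\in\mathsf W^P$, and that $P$ is cuspidal, because the non-compact factors of $\fk m_P$ are then copies of $\fk{sl}_2(\R)$.

For adjacent lifts, write $j\to i$ if the reflection in $\tilde\beta_j$ is applied first. A Dynkin diagram is a forest, so every choice of arrows occurs. Applying the reflections to $\rho$ one at a time gives $w\rho=\rho-\sum_{i\notin\Sigma}\delta_i\tilde\beta_i$, with $\delta_i$ as in \eqref{delta}. The second half of \eqref{delta} says that $\rho_0-\sum_i\delta_i\beta_i$ is orthogonal to $\beta_i$ for $i\in\Sigma$. So this form is $w\rho|_{\fk a_P}$. Its value on $\beta_i^\vee$ is the margin at $i$.
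\end{proof}

By Proposition \ref{prop-k} and monotonicity, $k_X(p)\ge r$ for all $p$. Theorem \ref{thmE} therefore gives
\begin{equation}\label{crit}
\LH{r}(X)\ne\{0\}\iff k_X(p)=r .
\end{equation}
An irreducible module of a product is a tensor product, so $k_X$ is additive over the irreducible factors by the K\"unneth formula. It thus suffices to prove Theorem \ref{thmD} for irreducible $X$. For the hyperbolic plane it is classical that $\LH{1}\ne\{0\}$ for all $p>1$; this is also the case $r=n=1$ of Theorem \ref{thmA}. \emph{From now on $X$ is irreducible and is not the hyperbolic plane.} Then $h_i\ge2$ for all $i$. In every pattern $\delta_i\ge1$ for all $i$, and some node lies outside $\Sigma$.

\begin{proposition}\label{minmax}
Let $p_0$ be the minimum of $\max_ih_i/\delta_i$ over the dominant patterns. Then $\LH{r}(X)\ne\{0\}$ if and only if $p>p_0$.
\end{proposition}

\begin{proof}
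The condition $\rho_0-\sum\delta_i\beta_i\ll(1-\frac2p)\rho_0$ means that $p>h_i/\delta_i$ for all $i$. For $p>2$, the claim thus follows from \eqref{crit}, Proposition \ref{prop-k} and Lemma \ref{patterns}.

Let $p\le2$. In every pattern some node $i\notin\Sigma$ receives no arrow, and then $\delta_i=1$. So $p_0\ge2\ge p$. On the other hand, an irreducible module of class $L^p$ is a discrete series. Its cohomology is concentrated in degree $\frac12\dim X>r$ \cite[II.5]{BW}, so $k_X(p)>r$.
\end{proof}

It remains to check that $p_0$ is the number $p_X$ of Table \ref{tab1}.

\subsection{Lower bounds}

\begin{lemma}\label{lower}
\begin{itemize}
\item[(a)] One has $p_0\ge\min_ih_i$.
\item[(b)] If $\mu_i>1$ and no lift of $i$ is adjacent to a lift of another node, then $p_0\ge h_i$.
\item[(c)] Let $i$ be a node with a single neighbour $j$. Suppose that $\mu_i\le2$, and that $\tilde a_{ij}=a_{ij}$ whenever the lifts are adjacent. If $\mu_i=1$, suppose moreover that $\fk g$ is split, that $a_{ij}=a_{ji}=1$, and that $j$ has exactly one other neighbour $l$. Then $p_0\ge h_i$.
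\end{itemize}
\end{lemma}

\begin{proof}
We saw that every pattern has a node with $\delta_i=1$, which gives (a). In (b), the node $i$ is outside $\Sigma$ and receives no arrow, so $\delta_i=1$.

For (c), we show that $\delta_i=1$ in every dominant pattern. Suppose first that $i\notin\Sigma$. An arrow $j\to i$ would make the margin at $i$ equal to $\mu_i-2-a_{ij}\delta_j<0$. So $\delta_i=1$. Suppose now that $i\in\Sigma$, so that $\mu_i=1$, $j\notin\Sigma$ and $2\delta_i=1+\delta_j$. An arrow $l\to j$ would give $\delta_j=1+a_{jl}\delta_l>1$, and the margin at $j$ would be $\delta_i-\delta_j=(1-\delta_j)/2<0$. So $\delta_j=1$ and $\delta_i=1$.
\end{proof}

\subsection{Optimal patterns and proof of Theorem \ref{thmD}}
We number the restricted roots as in \cite{Bou}, type $BC_r$ being numbered like $B_r$. Satake diagrams and multiplicities are listed in \cite[Chapter X, Table VI]{He}. The number $h_i$ is the sum of the coefficients in $2\rho$ of the lifts of $i$.

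\emph{Case 1: no two white nodes are adjacent.} This happens for the following algebras.
\begin{itemize}
\item $\fk{sl}_{r+1}(\mathbf H)$, with $h_i=4i(r+1-i)$.
\item $\fk{sp}(r,n)$, with $h_i=i(4n+4r+2-4i)$, except that $h_r=r(2r+1)$ if $n=r$.
\item $\fk{so}^*(4r+2)$, with $h_i=i(8r+2-4i)$.
\item $\fk e_{6(-14)}$, $\fk e_{6(-26)}$ and $\fk f_{4(-20)}$, with $(h_i)=(22,32)$, $(16,16)$ and $(22)$.
\end{itemize}
Here all $\mu_i$ exceed $2$. Every pattern has $\delta_i=1$ for all $i$, and is dominant. So $p_0=\max_ih_i$, which is the value in Table \ref{tab1}.

For each remaining algebra, we give a dominant pattern with $\max_ih_i/\delta_i=p_X$, together with the item of Lemma \ref{lower} and the node which yield $p_0\ge p_X$. The arrows form disjoint paths. The symbol $i\leadsto j$ denotes the path from $i$ to $j$; it is omitted if $j$ is not a node. We put $m=\lceil r/2\rceil$. Three observations shorten the verification.
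\begin{itemize}
\item Along a path, $\delta$ takes the values $1,2,3,\dots$. The only exception is the path starting at $r$ for $\fk{sp}_{2r}(\C)$, where the values are $1,3,4,\dots$. Outside $\Sigma$ and the paths, $\delta_i=1$.
\item The margin is zero on $\Sigma$, and non-negative where $\delta_i=1$. It is also non-negative if an arrow $i\to l$ leaves $i$, because $\delta_l>\delta_i$ and $a_{ij}\ge\tilde a_{ij}$ for all the arrows that we use. So only the last node of each path has to be examined. The tables give the margin there.
\item For $i\in\Sigma$ one has $h_i/\delta_i=(2+\sum_ja_{ij}h_j)/(1+\sum_ja_{ij}\delta_j)$. So the maximum of $h_i/\delta_i$ is attained outside $\Sigma$.
\end{itemize}

\emph{Case 2: the other algebras with $\fk g_\C$ simple.} See Table \ref{tab2}. For $\fk{su}(r,n)$, the lifts are taken in one half of the diagram. For $\fk e_{6(2)}$, the lifts of $3$ and $4$ are taken on different branches, so they are not adjacent.

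\begin{table}[ht]
\footnotesize
\setlength{\tabcolsep}{3pt}
\renewcommand{\arraystretch}{1.25}
\begin{tabular}{l|l|l|l|l|l}
$\fk g$&$h_i$&$\Sigma$&paths&margins&bound\\ \hline
$\fk{sl}_{r+1}(\R)$, $r\ge2$&$i(r+1-i)$&$m$&$1\leadsto m-1$&$\frac r2+1-m$&(a)\\
&&&$r\leadsto m+1$&$m-\frac r2$&\\
$\fk{so}(r,n)$, $n\ge r+2$&$i(n+r-1-i)$&&$1\leadsto r$&$n-r-2$&(a)\\
$\fk{so}(r,r+1)$, $r\ge2$&$i(2r-i)$&$r$&$1\leadsto r-1$&$1/2$&(a)\\
$\fk{so}(r,r)$, $r\ge4$&$i(2r-1-i)$; $h_{r-1}=h_r=\binom r2$&$r-1,r$&$1\leadsto r-2$&$1$&(a)\\
$\fk{sp}_{2r}(\R)$, $r\ge3$&$i(2r+1-i)$; $h_r=\binom{r+1}2$&$r$&$1\leadsto r-1$&$1$&(a)\\
$\fk{su}(r,n)$, $n>r$&$2i(n+r-i)$&&$1\leadsto r$&$2(n-r)$&(a)\\
$\fk{su}(r,r)$, $r\ge3$&$2i(2r-i)$; $h_r=r^2$&$r$&$1\leadsto r-1$&$2$&(c), $1$\\
$\fk{so}^*(4r)$, $r\ge3$&$i(8r-2-4i)$; $h_r=r(2r-1)$&&$r\leadsto r-1$&$3$&(b), $r-2$\\ \hline
$\fk e_{6(6)}$&$16,22,30,42,30,16$&$2,3$&$6\leadsto4$&$3/2$&(c), $1$\\
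$\fk e_{7(7)}$&$34,49,66,96,75,52,27$&$2,3$&$7\leadsto4$&$3/2$&(c), $1$\\
$\fk e_{8(8)}$&$92,136,182,270,220,168,114,58$&$2,3$&$8\leadsto4$&$3/2$&(c), $1$\\
$\fk f_{4(4)}$&$16,30,42,22$&$3$&$1\leadsto2$&$1$&(c), $4$\\
$\fk g_{2(2)}$&$10,6$&$1$&&&(a)\\
$\fk e_{6(2)}$&$22,42,60,32$&&$1\leadsto3$&$1$&(c), $4$\\
$\fk e_{7(-5)}$&$34,66,96,52$&&$1\leadsto3$&$3$&(b), $4$\\
$\fk e_{8(-24)}$&$58,114,168,92$&&$1\leadsto3$&$7$&(b), $4$\\
$\fk e_{7(-25)}$&$34,52,27$&&$3\leadsto2$&$7$&(b), $1$
\end{tabular}
\medskip
\caption{Optimal patterns in Case 2. Exceptions to the formula for $h_i$ follow the semicolon.}\label{tab2}
\end{table}

\emph{Case 3: $\fk g$ is complex.} Then $\mu_i=2$, the set $\Sigma$ is empty, and $h_i$ is twice its value for the split form. The Dynkin diagram of $\fk g_\C$ consists of two copies of the restricted diagram, which is a tree. So the lifts can be chosen so that arrows occur on any prescribed set of edges, and on no others. Table \ref{tab3} gives the patterns.

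In types $B_r$ and $G_2$, the lower bound is $\max_ih_i$. In types $C_r$ and $D_r$, the ends of the diagram have $h_i\le h_r$, while the other nodes have $h_i\le2h_r$ and $\delta_i\ge2$. In the remaining types the ratios are read off directly. For instance, in type $E_8$ one has $\delta=(1,1,2,2,3,2,1,1)$, and the largest ratio is $h_2=272$.

\begin{table}[ht]
\small
\renewcommand{\arraystretch}{1.15}
\begin{tabular}{l|l|l|l|l}
type&paths&margins&bound&$p_0$\\ \hline
$A_r$&$1\leadsto m$, \ $r\leadsto m+1$&$r+1-2m$, \ $2m+1-r$&(a)&$2r$\\
$B_r$, $r\ge2$&none&&(c), $r$&$2r^2$\\
$C_r$, $r\ge3$&$1\leadsto m$, \ $r\leadsto m+1$&$r+2-2m$, \ ${}\ge2m-r$&(c), $r$&$r(r+1)$\\
$D_r$, $r\ge4$&$1\leadsto m-1$, \ $r\leadsto m$&$r+2-2m$, \ ${}\ge2m-r$&(c), $r$&$r(r-1)$\\
$E_6$&$1\leadsto3$, \ $2\leadsto4$, \ $6\leadsto5$&$1,\ 3,\ 1$&(c), $2$&$44$\\
$E_7$, $E_8$&$1\leadsto3$, \ $2\leadsto4$, \ $7\leadsto5$&$1,\ 4,\ 0$&(c), $2$&$98$, $272$\\
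$F_4$&$1\leadsto2$, \ $4\leadsto3$&$1,\ 3$&(c), $4$&$44$\\
$G_2$&none&&(c), $1$&$20$
\end{tabular}
\medskip
\caption{Optimal patterns for the complex Lie algebras.}\label{tab3}
\end{table}

The three cases cover all non-compact simple real Lie algebras other than $\fk{sl}_2(\R)$, and in each of them $p_0=p_X$. With Proposition \ref{minmax}, this proves Theorem \ref{thmD}. \qed

\end{document}
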